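\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{{\mathbb{Z}^d}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathrm{A}}
\newcommand{\Hg}{\mathcal{H}_{\mathrm{grad}}}
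\newcommand{\Hs}{\mathcal{H}_{\mathrm{sol}}}
\newcommand{\PG}{\mathbb{P}^{\mathcal G}}
\newcommand{\EG}{\mathbb{E}^{\mathcal G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title[Quenched heat kernel bounds for a tagged particle]{Quenched heat kernel bounds and limit theorems for a tagged particle in the exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove matching Gaussian upper and lower bounds for the law of a tagged particle in the symmetric simple exclusion process on $\Z^d$, $d \ge 2$, for almost every initial configuration. We also prove a quenched local limit theorem, and a quenched invariance principle that answers a question of Kipnis and Varadhan. The proofs rest on a Nash inequality for the law of the tagged particle given the unlabelled configuration at integer times.
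\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Three statements describe the large-scale behavior of a reversible random walk in a typical realization of a random environment: two-sided Gaussian bounds, an invariance principle, and a local limit theorem. On supercritical percolation clusters they were proved in \cite{bar}, in \cite{sidszn,berbis,matpia}, and in \cite{barham} respectively. Parts of this theory extend to degenerate, time-dependent or doubly stochastic environments, see for instance \cite{ads,mo,toth}.

Much less is known for a tagged particle in the symmetric exclusion process, because the particle modifies the medium through which it moves. Kipnis and Varadhan \cite{kipvar} proved an invariance principle in equilibrium, see also \cite{dfgw}. They asked in \cite[Remark~1.10]{kipvar} whether it holds for almost every initial configuration. Out of equilibrium and in dimension $d \ge 2$, the results of \cite{qua,rez} describe the average behavior of many tagged particles. The recent quantitative homogenization results for particle systems, such as \cite{gmn,fgw}, concern the particle density and not an individual particle.

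The closest work to ours is that of Giunti, Gu and Mourrat \cite{ggm}. Fix $d \ge 2$ and $\rho \in (0,1)$. Let $X_t$ be the position of the tagged particle, and let $\PP_{(x,\eta)}$ be the law of the process started from the configuration $\eta$ with the tag at $x$. Under the measure $\la \,\cdot\,|\,0\ra$, the origin is occupied, and the other sites are occupied independently with probability $\rho$. It is shown in \cite{ggm} that for $p \ge 2$ and $\eps > 0$,
\begin{equation}\label{e.ggm}
\sum_{x \in \Zd} \big\la \PP_{(0,\eta)}[X_t = x]^p \,\big|\, 0\big\ra \le C t^{(1-p)\frac d2},
\qquad
\big\la \PP_{(0,\eta)}[X_t = x]^p \,\big|\, 0\big\ra^{\frac 1p} \le C t^{-\frac d2+\eps}.
\end{equation}
That paper also contains an averaged off-diagonal bound, without the prefactor $t^{-d/2}$, and records the question of Kipnis and Varadhan as open. We know of no later improvement of these bounds, and of no answer to the question.

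We prove all three statements for the tagged particle. Set
\[
\Phi(t,x) := |x| \log\Big(1+\frac{|x|}{t}\Big),
\]
a quantity comparable to $|x|^2/t$ when $|x| \le t$.

\begin{theorem}[Quenched Gaussian bounds]\label{t.main}
There exist $C(d,\rho) < \infty$, $\gamma(d,\rho) > 0$ and a random time $T(\eta) \ge 1$ satisfying
\begin{equation}\label{e.tail}
\la \1_{\{T > t\}} \,|\, 0\ra \le C \exp(-t^\gamma) \qquad (t \ge 0),
\end{equation}
such that for every $t \ge T(\eta)$ and every $x \in \Zd$,
\begin{equation}\label{e.main}
C^{-1} t^{-\frac d2} e^{-C\Phi(t,x)} \le \PP_{(0,\eta)}[X_t = x] \le C t^{-\frac d2} e^{-\Phi(t,x)/C}.
\end{equation}
\end{theorem}

\begin{corollary}\label{c.main}
For every $p \ge 1$, there exists $C(d,\rho,p) < \infty$ such that for all $t > 0$ and $x \in \Zd$,
\[
\big\la \PP_{(0,\eta)}[X_t = x]^p \,\big|\, 0\big\ra^{\frac 1p} \le C (1+t)^{-\frac d2} e^{-\Phi(t,x)/C}.
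\]
\end{corollary}

The corollary removes the $\eps$ from the second bound in \eqref{e.ggm}, and gives the first one by summation. Next, let $D = D(d,\rho) > 0$ be the self-diffusion coefficient, defined in \eqref{e.D} below, and let
\[
\bar p_t(x) := (2\pi D t)^{-\frac d2} \exp\Big(-\frac{|x|^2}{2Dt}\Big).
\]

\begin{theorem}[Quenched local limit theorem]\label{t.llt}
For every $\eps > 0$, there exists a random time $T_\eps(\eta)$, satisfying \eqref{e.tail} with constants that may also depend on $\eps$, such that for every $t \ge T_\eps(\eta)$,
\[
\sup_{x \in \Zd} \big| \PP_{(0,\eta)}[X_t = x] - \bar p_t(x) \big| \le \eps\, t^{-\frac d2}.
\]
\end{theorem}

\begin{theorem}[Quenched invariance principle]\label{t.qip}
For $\la\,\cdot\,|\,0\ra$-almost every $\eta$, the law of $(\lambda^{-1/2} X_{\lambda t})_{t \ge 0}$ under $\PP_{(0,\eta)}$ converges in the Skorokhod topology, as $\lambda \to \infty$, to that of a Brownian motion with covariance matrix $D\,\mathrm{Id}$.
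\end{theorem}

The bounds \eqref{e.main} have the same form as those for the simple random walk, over the whole range of $x$. The random time cannot be dispensed with: if $\eta$ fills a sufficiently large ball around the origin, then $\PP_{(0,\eta)}[X_t = 0]$ is close to $1$. We do not identify the best exponent $\gamma$, and we obtain no rate of convergence in Theorem~\ref{t.llt}.

\subsection{Sketch of proof for the heat equation with an incompressible drift}\label{ss.sketch}

Let $p_{s,t}(x,y)$ be the transition density of a Brownian motion with a smooth, time-dependent, divergence-free drift, and let $u_s := p_{0,s}(0,\cdot)$. The drift does not appear in the energy identity
\begin{equation}\label{e.energy}
\partial_s \int u_s^2 = -\int |\nabla u_s|^2.
\end{equation}
Nash's argument \cite{nash} therefore gives $\int u_s^2 \le C s^{-d/2}$. A similar bound holds for $v_s := p_{s,t}(\cdot,y)$, and the formula $p_{0,t}(0,y) = \int u_s v_s$ yields $p_{0,t}(0,y) \le C t^{-d/2}$.

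By \eqref{e.energy} again, there is a time $s \in [t/3,2t/3]$ at which $\int |\nabla u_s|^2 \le C t^{-d/2-1}$. At this time, $u_s$ is nearly constant on cubes $Q$ of side length $\delta\sqrt t$, so that
\[
p_{0,t}(0,y) = \sum_Q \frac 1{|Q|} \int_Q u_s \int_Q v_s + O\big(\delta t^{-\frac d2}\big).
\]
A local limit theorem thus follows from central limit theorems for the forward and backward processes. Finally, since $u_{\delta t} \le C(\delta t)^{-d/2}$, it suffices to prove these for initial laws with a bounded density on the diffusive scale, provided that the process does not travel far before time $\delta t$.

\subsection{Difficulties in the case of the tagged particle}

As stressed in \cite{ggm}, one cannot first sample the other particles and then run the tagged particle among them. One can sample the unlabelled process first, but its trajectory determines that of the tagged particle. Our starting point is to reveal the unlabelled process \emph{at integer times only}. Given this information, the tagged particle is a Markov chain, and its transition kernels are doubly stochastic because the dynamics permutes the particles. Two nearby particles may have traded places between consecutive observations, and this provides a substitute for \eqref{e.energy}. A related conditioning underlies the chameleon process of Morris \cite{morris}, see also \cite{oliveira}.

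The resulting Dirichlet form degenerates in full and in empty regions. We handle this with a Sobolev inequality, as in \cite{ads}. A more serious problem is that the conditional kernels are not explicit, so we cannot estimate their drift. Instead, we use the pointwise bound to replace one particle by an average over a positive fraction of all particles. We show that such averages concentrate, using the forward and backward martingales of Lyons and Zheng \cite{lz}. All exceptional events have stretched exponentially small probability. We can therefore apply the estimates at many space-time points at once, and obtain Gaussian bounds by chaining.

\subsection{Outline of the paper}

Section~\ref{s.notation} introduces the conditional heat kernel and reduces the main results to Theorem~\ref{t.cond} and Proposition~\ref{p.far}. Section~\ref{s.mart} contains the estimates on many particles, and Section~\ref{s.nash} the Nash argument. They are combined in Section~\ref{s.proofs}. Two technical lemmas are proved in the appendix.

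\section{Notation and reformulation}\label{s.notation}

Let $\B$ be the set of nearest-neighbor edges of $\Zd$, let $B_\ell := \{-\ell,\dots,\ell\}^d$, and let $\B_\ell$ be the set of edges contained in $B_\ell$. We write $|\cdot|$ for the Euclidean norm and $(\ee_j)$ for the canonical basis. Unless stated otherwise, the constants $c, C$ depend only on $d$ and $\rho$. The state space is
\[
\Omega := \{\zeta = (x,\eta) \in \Zd \times \{0,1\}^{\Zd} : \eta(x) = 1\},
\]
and $\Omega_\ell$ is defined in the same way with $B_\ell$ in place of $\Zd$. For $e \in \B$, we define $\zeta^e$ as follows. If exactly one endpoint of $e$ is occupied, then the particle there moves to the other endpoint, and keeps the tag if it has it. Otherwise $\zeta^e = \zeta$. We set $\nabla_e f(\zeta) := f(\zeta^e) - f(\zeta)$, so that the generator of the process is $\cL = \sum_{e \in \B} \nabla_e$. Let $\la\,\cdot\,|\,x\ra$ be the translate of $\la\,\cdot\,|\,0\ra$ in which the tag is at $x$. Each map $\zeta \mapsto \zeta^e$ is an involution that preserves the measure $\mu := \sum_x \la\,\cdot\,|\,x\ra$.

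We follow all particles at once. Under $\P$, the configuration $\eta_0$ is i.i.d.\ Bernoulli with parameter $\rho$, and each edge $e$ carries an independent Poisson clock $N_e$ of rate one on $\R$. Applying the above move whenever $e$ rings, forward and backward in time, defines $(\eta_t)_{t \in \R}$. The joint law of this process and the clocks is invariant under space-time translations and time reversal. Let $O_s := \{x : \eta_s(x) = 1\}$. For $x \in O_s$ and $t \in \R$, let $X^{s,x}_t$ be the position at time $t$ of the particle that is at $x$ at time $s$. The map $x \mapsto X^{s,x}_t$ is a bijection from $O_s$ to $O_t$. We abbreviate
\[
X^x_t := X^{0,x}_t, \qquad X_t := X^0_t, \qquad X^{*,x}_t := \sup_{0 \le s \le t}|X^x_s - x|, \qquad X^*_t := X^{*,0}_t.
\]
A statement about $X^{s,x}$ is only required to hold on the event $\{x \in O_s\}$. The number of jumps of a given particle is dominated by a Poisson process of rate $2d$.

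Let $\G := \sigma(\eta_n, n \in \Z)$, and write $\PG$ and $\EG$ for conditional probability and expectation given $\G$. For $m,n \in \Z$, the \emph{conditional heat kernel} is
\[
p_{m,n}(x,y) := \PG[x \in O_m,\ X^{m,x}_n = y].
\]
By the Markov property, the restrictions of the clocks to the intervals $(k,k+1]$ are independent under $\PG$, and the law of the $k$-th one depends only on $(\eta_k,\eta_{k+1})$. Hence each particle satisfies the Markov property at integer times under $\PG$, and $p_{m,n}$ depends only on the $\eta_k$ with $k$ between $m$ and $n$. For such $k$, we have
\begin{equation}\label{e.ck}
p_{m,n}(x,y) = p_{n,m}(y,x) = \sum_z p_{m,k}(x,z)\, p_{n,k}(y,z).
\end{equation}

We say that an event $E_n$ holds \emph{with overwhelming probability} (w.o.p.) if $\P[E_n^c] \le C\exp(-n^\gamma)$ for some $C < \infty$ and $\gamma > 0$. Here the constants may depend on any parameter that is held fixed as $n \to \infty$. In proving such a statement, we always assume that $n$ is large. We will use the following rules, often without mention.
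\begin{itemize}
\item[(R1)] Union bounds over polynomially many events are allowed. In particular, suppose that a statement about the particle started at $(0,0)$ holds w.o.p.\ on the time scale $n$, and fix $A \ge 1$. Then w.o.p.\ it holds simultaneously for all integer starting points in $[-n^A,n^A]^{d+1}$, all integer time scales in $[n^{1/A},n^A]$, and both directions of time.
\item[(R2)] If $E_n$ holds w.o.p., then by Markov's inequality there is $\gamma > 0$ such that, for any $\sigma$-algebra $\F$, w.o.p.\ $\P[E_n^c \,|\, \F] \le \exp(-n^\gamma)$. In particular, if $|Y| \le n^A$ always and $|Y| \le y$ w.o.p., then $\EG|Y| \le y+1$ w.o.p.
\item[(R3)] Let $Y$ be a function of $\eta_0$ whose range of dependence and supremum norm are $n^{o(1)}$. The average of the translates of $Y$ over a cube of side length at least $n^{1/10}$ is w.o.p.\ within $n^{-1/20}$ of $\E[Y]$. This is Hoeffding's inequality, applied on sublattices.
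\end{itemize}
Let $q_t$ be the heat kernel of the random walk that crosses each edge at rate one. By duality and Liggett's correlation inequality \cite[Theorem~VIII.1.1 and Proposition~VIII.1.7]{lig}, for every finite $\Lambda \subseteq \Zd$,
\begin{equation}\label{e.liggett}
\E[\eta_t(y) \,|\, \eta_0] = q_t * \eta_0(y), \qquad \P[\eta_t \equiv 1 \text{ on } \Lambda \,|\, \eta_0] \le \prod_{y \in \Lambda} q_t * \eta_0(y),
\end{equation}
and likewise for $1-\eta$. Since $\sum_y q_n(y)^2 \le Cn^{-d/2}$, Hoeffding's inequality shows that for every $\eps > 0$,
\begin{equation}\label{e.density}
|q_n * \eta_0(0) - \rho| \le \eps \qquad \text{w.o.p.}
\end{equation}

The results of the introduction follow from the next two statements. A rectangle is a product of $d$ intervals.

\begin{theorem}[Conditional heat kernel]\label{t.cond}
There exists $C(d,\rho) < \infty$ such that for every $K \ge 1$ and $\eps > 0$, the following hold with overwhelming probability.
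\begin{itemize}
\item[(i)] $\PG[X_n^* \ge K\sqrt n] \le Ce^{-K/C}$.
\item[(ii)] $p_{0,n}(0,y) \le Cn^{-\frac d2}\exp(-|y|^2/(Cn))$ for all $|y| \le n^{3/5}$.
\item[(iii)] $\big|\PG[X_n \in Q] - \int_Q \bar p_n\big| \le \eps$ for all rectangles $Q$.
\item[(iv)] $|p_{0,n}(0,y) - \rho^{-1}\eta_n(y)\bar p_n(y)| \le \eps n^{-\frac d2}$ for all $y$.
\item[(v)] $p_{0,n}(0,y) \ge C^{-1}\eta_n(y)\, n^{-\frac d2}\exp(-C|y|^2/n)$ for all $|y| \le n^{9/10}$.
\end{itemize}
\end{theorem}

\begin{proposition}[Large distances]\label{p.far}
There exists $C(d,\rho) < \infty$ such that
\begin{equation}\label{e.annealed}
\P[0 \in O_0,\ X^*_t \ge R] \le Ce^{-\Phi(t,R)/C} \qquad (t > 0,\ R \ge 0),
\end{equation}
and such that, with overwhelming probability,
\begin{equation}\label{e.farlower}
\PP_{(0,\eta_0)}[X_n = y] \ge e^{-C\Phi(n,y)} \qquad \text{for all } |y| \ge n^{9/10}.
\end{equation}
\end{proposition}

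\begin{proof}[Proofs of Theorem~\ref{t.main} and Corollary~\ref{c.main} from Theorem~\ref{t.cond} and Proposition~\ref{p.far}]
Write $P_t(y) := \PP_{(0,\eta_0)}[X_t = y]$, so that $P_n(y) = \E[p_{0,n}(0,y) \,|\, \eta_0]$. For $t \in [n,n+1]$, we have $e^{-2d}P_n \le P_t \le e^{2d}P_{n+1}$. It thus suffices to show that \eqref{e.main} holds w.o.p.\ for $t = n$. We then let $T$ be the smallest positive integer from which on it always holds.

By (R2), there is $\gamma \in (0,1/10)$ such that w.o.p.\ the probability given $\eta_0$ that (ii) or (v) fails is at most $\exp(-n^{2\gamma})$. This gives the upper bound for $|y|^2 \le n^{1+\gamma}$. For the other values of $y$, we have $\Phi(n,y) \ge cn^\gamma$. By \eqref{e.annealed}, the event $P_n(y) > e^{-\Phi(n,y)/(2C)}$ has probability at most $Ce^{-\Phi(n,y)/(2C)}$. The sum of these probabilities is at most $C\exp(-n^{\gamma/2})$, and $e^{-\Phi(n,y)/(4C)} \le n^{-d/2}$. The upper bound follows.

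For $|y| \le n^{9/10}$, by \eqref{e.liggett} and \eqref{e.density}, w.o.p.\ the probability given $\eta_0$ that (v) holds and $\eta_n(y) = 1$ is at least $\rho/2$. This gives the lower bound in this range, and \eqref{e.farlower} covers the rest.

For the corollary, we use the theorem on the event $\{T \le t\}$. On its complement, we use $P_t(x) \le 1$ to write
\[
\la P_t(x)^p \1_{\{T > t\}} \,|\, 0\ra \le \la P_t(x) \,|\, 0\ra^{\frac12} \la \1_{\{T > t\}} \,|\, 0\ra^{\frac12},
\]
and apply \eqref{e.annealed} and \eqref{e.tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.llt} from Theorem~\ref{t.cond}]
Let $t \in [n,n+1)$. The clocks after time $n$ are independent of the past, so
\[
P_t(y) = \E\Big[\sum_{z \in O_n} p_{0,n}(0,z)\1_{\{X^{n,z}_t = y\}} \,\Big|\, \eta_0\Big],
\qquad \text{while} \quad \sum_{z \in O_n}\1_{\{X^{n,z}_t = y\}} = \eta_t(y).
\]
By (iv) and (R2), w.o.p.\ we can replace $p_{0,n}(0,z)$ by $\rho^{-1}\bar p_n(z)$, for all such $t$ and all $y$, with a total error of at most $2\eps n^{-d/2}$. We have $|\bar p_n(z) - \bar p_t(y)| \le C(1+|z-y|)n^{-(d+1)/2}$, and the event $X^{n,z}_t = y$ has probability at most $Ce^{-|z-y|}$ given $\eta_0$. Hence
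\[
\big|P_t(y) - \rho^{-1}\bar p_t(y)\, q_t * \eta_0(y)\big| \le 3\eps n^{-\frac d2}.
\]
By \eqref{e.density} and the identity $q_t = q_{t-n} * q_n$, w.o.p.\ we have $|q_t * \eta_0(y) - \rho| \le \eps$ for all such $t$ and all $|y| \le n$. Since $\bar p_t(y)$ is negligible for $|y| > n$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.qip} from Theorem~\ref{t.cond}]
By (R1) and the Borel--Cantelli lemma, the following holds almost surely. For all rational $K$ and $\eps$ and all large $n$, statements (i) and (iii) are valid for all integer starting points in $[-n^2,n^2]^{d+1}$ and all time scales in $[\sqrt n,n^2]$. We fix such a realization and work under $\PG$.

Let $S \ge 1$, $\delta \in (0,1)$ and $m := \lceil \delta n\rceil$. By (i) and the Markov property, for $n$ large, the probability that $|X_s - X_{jm}| \ge K\sqrt m$ for some $j \le S/\delta$ and $s \in [jm,(j+1)m]$ is at most $CS\delta^{-1}e^{-K/C}$. Taking $\delta = K^{-4}$ with $K$ large, we see that $(X_{nt}/\sqrt n)_{t \ge 0}$ is tight, with continuous limit points. By (iii) and the Markov property, its increments are asymptotically independent and Gaussian, with the required covariance.

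The invariance principle therefore holds under $\PG$, almost surely. We average given $\eta_0$, using dominated convergence for a countable convergence-determining family of test functions. Since the limit is continuous, the restriction to integer values of $\lambda$ is immaterial.
\end{proof}

\section{Martingale estimates}\label{s.mart}

In this section, we show that the particles in a ball of radius $\sqrt n$ behave diffusively as a group. We use Freedman's inequality in the following form, see \cite{freedman}, and the proof of \cite[Lemma~A.2]{ggm} for continuous time. Let $M$ be a compensated sum of jumps of size at most $1$, whose predictable quadratic variation at time $t$ is at most $v$. Then for $\lambda, R > 0$,
\begin{equation}\label{e.freedman}
\E\big[e^{\lambda M_t}\big] \le e^{v(e^\lambda - 1 - \lambda)}, \qquad \P\Big[\sup_{s \le t}|M_s| \ge R\Big] \le 2e^{-\Phi(v,R)/2}.
\end{equation}

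\subsection{Forms and martingales}

A \emph{form} is a family $\psi = (\psi_e)_{e \in \B}$ of real functions on $\Omega$ that is invariant under simultaneous translations of $e$ and $\zeta$, and satisfies $\psi_e(\zeta^e) = -\psi_e(\zeta)$. Let $\cH$ be the Hilbert space of forms with finite norm $\|\cdot\|$ for the scalar product
\[
(\phi,\psi) := \sum_{e \in \B}\la \phi_e\psi_e \,|\, 0\ra.
\]
A form is \emph{local} if the functions $\psi_e(0,\cdot)$ depend on finitely many sites and vanish for all but finitely many $e$. We then set $\dv\psi := \sum_e \psi_e$. A translation-invariant function $g$ on $\Omega$ is \emph{local} if $g(0,\cdot)$ depends on finitely many sites. Since the moves preserve $\mu$, for every local form $\psi$ and every translation-invariant $f$ with $\la |f| \,|\, 0\ra < \infty$,
\begin{equation}\label{e.ibp}
(\nabla f,\psi) = -2\la f \dv\psi \,|\, 0\ra.
\end{equation}
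Let $\Hg$ be the space of gradients of local functions, and $\Hs$ the space of local forms with zero divergence. These spaces are orthogonal by \eqref{e.ibp}, and their sum is dense in $\cH$ by Lemma~\ref{l.helmholtz}.

For $\theta \in \R^d$, let $\xi_\theta(x,\eta) := \theta\cdot x$. Then $\nabla\xi_\theta$ is a local form, and $D$ is defined by
\begin{equation}\label{e.D}
D|\theta|^2 = \inf_{\phi \in \Hg}\|\nabla\xi_\theta + \phi\|^2.
\end{equation}
The right side is a multiple of $|\theta|^2$ by the symmetries of the lattice. We have $\dv\nabla\xi_{\ee_j} = \eta(x-\ee_j) - \eta(x+\ee_j)$. Since $d \ge 2$, we can fix a path $-\ee_j = z_0, z_1,\dots,z_4 = \ee_j$ that avoids the origin, and define
\[
\sigma^j_e(0,\eta) := \nabla_e\xi_{\ee_j}(0,\eta) + \sum_{i=1}^4 \1_{\{e = \{z_{i-1},z_i\}\}}\big(\eta(z_i) - \eta(z_{i-1})\big).
\]
We extend this by translation invariance, and get
\begin{equation}\label{e.sigma}
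\sigma^j \in \Hs, \qquad (\sigma^j,\nabla\xi_\theta) = 2(1-\rho)\theta_j.
\end{equation}
In particular, $D > 0$.

For $x \in O_0$, let $\zeta^x_s := (X^x_s,\eta_s)$. To a local form $\psi$, we associate
\[
I^{\psi,x}_t := \sum_e \int_{(0,t]}\psi_e(\zeta^x_{s-})\,\d N_e(s), \qquad M^{\psi,x}_t := I^{\psi,x}_t - \int_0^t \dv\psi(\zeta^x_s)\,\d s.
\]
The process $M^{\psi,x}$ is a martingale. Given a horizon $t > 0$ and $y \in O_t$, let $\hat M^{\psi,y}$ be the same martingale for the reversed process $(\eta_{t-s})_{s \ge 0}$. Reversing time changes the sign of each term in $I^{\psi,x}$. Hence, with $y = X^x_t$, for $s = t$ and for all but finitely many $s \in [0,t]$,
\begin{equation}\label{e.lz}
\begin{aligned}
2I^{\psi,x}_s &= M^{\psi,x}_s - \big(\hat M^{\psi,y}_t - \hat M^{\psi,y}_{t-s}\big),\\
-2\int_0^s \dv\psi(\zeta^x_r)\,\d r &= M^{\psi,x}_s + \big(\hat M^{\psi,y}_t - \hat M^{\psi,y}_{t-s}\big).
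\end{aligned}
\end{equation}

\subsection{Displacement estimates}

Let $M^x$ and $\hat M^y$ be the $\R^d$-valued martingales associated with the forms $(\nabla\xi_{\ee_j})_{j \le d}$. Let $M^{*,x}$ and $\hat M^{*,y}$ be the suprema of their norms over $[0,t]$. By \eqref{e.lz},
\begin{equation}\label{e.lz2}
X^{*,x}_t \le 2\max\big(M^{*,x},\hat M^{*,y}\big), \qquad y = X^x_t.
\end{equation}

\begin{proof}[Proof of \eqref{e.annealed}]
By translation invariance and time reversal,
\begin{align*}
\sum_y \P\big[0 \in O_0,\ X_t = y,\ \hat M^{*,y} \ge \tfrac R2\big] &= \sum_y \P\big[-y \in O_0,\ X^{-y}_t = 0,\ \hat M^{*,0} \ge \tfrac R2\big]\\
&= \P\big[0 \in O_0,\ M^{*,0} \ge \tfrac R2\big].
\end{align*}
We conclude by \eqref{e.lz2} and \eqref{e.freedman}, since $\Phi(t,aR) \ge a^2\Phi(t,R)$ for $a \in [0,1]$.
\end{proof}

\begin{lemma}[Few particles travel far]\label{l.count}
For every $n \ge 1$ and $R > 0$, with probability at least $1 - 2e^{-\sqrt n}$,
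\[
\#\{x \in O_0 : |x| \le R,\ X^{*,x}_n \ge R\} \le Cn^{\frac d2}e^{-R/(C\sqrt n)} + 2\sqrt n.
\]
\end{lemma}

\begin{proof}
Let $a_x := \frac14\max(R,|x|)$. If $x$ is counted on the left and $y = X^x_n$, then $R$, $|x|$ and $|y|$ are all at most $2X^{*,x}_n$. By \eqref{e.lz2}, either $M^{*,x} \ge a_x$ or $\hat M^{*,y} \ge a_y$. Since $x \mapsto y$ is injective, it suffices by time reversal to estimate
\[
N := \#\{x \in O_0 : M^{*,x} \ge a_x\}.
\]
We condition on $\eta_0$. Let $x_1,\dots,x_k \in O_0$ be distinct, let $\theta_1,\dots,\theta_k \in \{\pm\ee_1,\dots,\pm\ee_d\}$, and let $\tau_i$ be the first time at which $\theta_i\cdot M^{x_i} \ge a_{x_i}/d$. Two particles never jump at the same time. Therefore the martingale $\sum_i \theta_i\cdot M^{x_i}_{s\wedge\tau_i}$ has jumps of size at most $1$, and its predictable quadratic variation at time $n$ is at most $2kn$. By \eqref{e.freedman} with $\lambda = n^{-1/2}$, the probability that $\tau_i \le n$ for all $i$ is at most $\prod_i \exp(2 - a_{x_i}/(d\sqrt n))$. Summing over the $\theta_i$ and over the sets $\{x_1,\dots,x_k\}$, we get
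\[
\P[N \ge k] \le \frac{b^k}{k!} \le \Big(\frac{eb}{k}\Big)^k, \qquad b := 2de^2\sum_{x \in \Zd}e^{-a_x/(d\sqrt n)} \le Cn^{\frac d2}e^{-R/(C\sqrt n)}.
\]
We choose $k = \lceil e^2b + \sqrt n\rceil$.
\end{proof}

\subsection{A central limit theorem for many particles}

By \emph{$K$-weights} we mean a random function $w : \Zd \to [0,1]$ that is measurable with respect to $(\eta_s)_{s \le 0}$ and supported in $\{x \in O_0 : |x| \le K\sqrt n\}$. The weights may depend on $n$, and the probability bounds below are uniform over their choice.

\begin{proposition}\label{p.many}
Let $\theta \in \R^d$ and $\eps > 0$, and let $w$ be $1$-weights. With overwhelming probability,
\[
\Big|\sum_x w(x)\Big(e^{i\theta\cdot(X^x_n - x)/\sqrt n} - e^{-D|\theta|^2/2}\Big)\Big| \le \eps n^{\frac d2}.
\]
\end{proposition}

We first prove the corresponding statement for martingales.

\begin{lemma}\label{l.many}
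Let $\psi$ be a local form, let $K \ge 1$ and $\eps > 0$, and let $w$ be $K$-weights. With overwhelming probability,
\[
\Big|\sum_x w(x)\Big(e^{iM^{\psi,x}_n/\sqrt n} - e^{-\|\psi\|^2/2}\Big)\Big| \le \eps n^{\frac d2}.
\]
\end{lemma}

\begin{proof}
In this proof, $C$ may depend on $\psi$ and $K$, but not on $\eps$. Let $\Gamma := \sum_e \psi_e^2$ and
\[
Z^x_t := \exp\Big(\frac{i}{\sqrt n}M^{\psi,x}_t + \frac1{2n}\int_0^t \Gamma(\zeta^x_s)\,\d s\Big).
\]
For $t \le n$ we have $|Z^x_t| \le C$. Moreover, with $\psi_e$ evaluated at $\zeta^x_{t-}$,
\[
\frac{\d Z^x_t}{Z^x_{t-}} = \sum_e\big(e^{i\psi_e/\sqrt n} - 1\big)(\d N_e(t) - \d t) + \sum_e\Big(e^{i\psi_e/\sqrt n} - 1 - \frac{i\psi_e}{\sqrt n} + \frac{\psi_e^2}{2n}\Big)\d t.
\]
The last sum is $O(n^{-3/2})$. At any given time, each clock affects at most $C$ of the $Z^x$, and each $Z^x$ is affected by at most $C$ clocks. Up to an error $O(n^{(d-1)/2})$, the process $\sum_x w(x)(Z^x_t - 1)$ is thus a martingale, with jumps $O(n^{-1/2})$ and predictable quadratic variation at most $Cn^{d/2}$. By \eqref{e.freedman}, w.o.p.\ $|\sum_x w(x)(Z^x_n - 1)| \le \eps n^{d/2}$. With $h := \Gamma - \|\psi\|^2$, it remains to show that w.o.p.
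\begin{equation}\label{e.ergodic}
\sum_x w(x)\min\Big(1,\frac1n\Big|\int_0^n h(\zeta^x_s)\,\d s\Big|\Big) \le 4\eps n^{\frac d2}.
\end{equation}

By Lemma~\ref{l.count}, there is $K' = K'(K,\eps)$ such that w.o.p.\ at most $\eps n^{d/2}$ of the particles in this sum leave the box $B := B_{\lceil K'\sqrt n\rceil}$ by time $n$. We only need to consider the others.

Let $r$ be larger than the range of $h$. Let $h_r$ be the local function such that $h_r(0,\cdot)$ is the conditional expectation of $h(0,\cdot)$ given the number of particles in $B_r\setminus\{0\}$. Since $\la h \,|\, 0\ra = 0$, the law of large numbers gives $\la |h_r| \,|\, 0\ra \to 0$ as $r \to \infty$. By (R3), we can fix $r$ so that for each $s$, w.o.p.,
\[
\sum_{y \in B\cap O_s}|h_r(y,\eta_s)| \le \eps n^{\frac d2}.
\]
By Fubini's theorem and Markov's inequality, w.o.p.\ this fails only for a set of times $s \in [0,n]$ of measure at most $1$. The contribution of $h_r$ to \eqref{e.ergodic} is then at most $2\eps n^{d/2}$.

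Finally, the set $B_r\setminus\{0\}$ is connected, so the exchange dynamics in it is irreducible once the number of particles is fixed. Hence there is a function $G$ of the configuration in this set such that
\[
(h - h_r)(0,\cdot) = \sum_{e \subseteq B_r\setminus\{0\}}\nabla_e G.
\]
These edges do not move the tag, so this says that $h - h_r = \dv\varphi$ for a local form $\varphi$. By \eqref{e.lz} and \eqref{e.freedman}, w.o.p.\ we have $|\int_0^n \dv\varphi(\zeta^x_s)\,\d s| \le n^{3/4}$ for all particles that start and end in $B$. This proves \eqref{e.ergodic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.many}]
By Lemma~\ref{l.count}, we can fix $K$ such that w.o.p.\ at most $\eps n^{d/2}$ particles with $|x| \le \sqrt n$ satisfy $|X^x_n| > K\sqrt n$. Let $\delta > 0$. By Lemma~\ref{l.helmholtz}, we can write
\[
\nabla\xi_\theta = \sigma + \nabla g + 2\psi, \qquad \sigma \in \Hs, \quad g \text{ and } \psi \text{ local}, \quad \|\psi\| \le \delta.
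\]
Projecting on the orthogonal complement of $\Hg$ gives $\big|\|\sigma\| - \sqrt D|\theta|\big| \le 2\delta$. By \eqref{e.lz}, with $y = X^x_n$,
\[
\theta\cdot(X^x_n - x) = M^{\sigma,x}_n + g(\zeta^x_n) - g(\zeta^x_0) + M^{\psi,x}_n - \hat M^{\psi,y}_n.
\]
Since $|e^{ia} - 1|^2 = 2\,\mathrm{Re}(1 - e^{ia})$, Lemma~\ref{l.many} with weights equal to $1$ shows that w.o.p.
\[
\sum_{x \in O_0,\ |x| \le K\sqrt n}\big|e^{iM^{\psi,x}_n/\sqrt n} - 1\big|^2 \le CK^d\delta^2n^{\frac d2}.
\]
The same holds for the backward martingales. By the Cauchy--Schwarz inequality and the boundedness of $g$, w.o.p.
\[
\sum_x w(x)\big|e^{i\theta\cdot(X^x_n - x)/\sqrt n} - e^{iM^{\sigma,x}_n/\sqrt n}\big| \le (3\eps + CK^d\delta)n^{\frac d2}.
\]
We choose $\delta = \eps K^{-d}$ and apply Lemma~\ref{l.many} to $\sigma$. This gives the result with $C\eps$ in place of $\eps$.
\end{proof}

\section{Nash inequalities}\label{s.nash}

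We now prove the analogues of the two energy estimates of Subsection~\ref{ss.sketch}. We work on the event $\{0 \in O_0\}$ and set
\[
u_k := p_{0,k}(0,\cdot), \qquad a_k := \sum_x u_k(x)^2, \qquad \F_k := \sigma(\eta_0,\dots,\eta_k).
\]
We write $u_k(Q) := \sum_{x \in Q}u_k(x)$. An integer $\ell$ is \emph{admissible} if $n^{1/10} \le \ell \le \sqrt n$. For such $\ell$, we tile $\Zd$ with cubes of $\ell^d$ sites, denote by $\cQ_\ell$ the set of those that meet $B_{n^2}$, and define
\[
V_{k,\ell} := \sum_{Q \in \cQ_\ell}\ \sum_{x \in Q\cap O_k}\Big(u_k(x) - \frac{u_k(Q)}{|Q\cap O_k|}\Big)^2.
\]

\begin{theorem}[On-diagonal bound]\label{t.nash}
There exists $C(d,\rho) < \infty$ such that, with overwhelming probability,
\begin{equation}\label{e.sup}
\sup_y p_{0,n}(0,y) \le Cn^{-\frac d2},
\end{equation}
and there is an integer $k \in [n/3,2n/3]$ such that
\begin{equation}\label{e.flat}
V_{k,\ell} \le C\ell^2n^{-\frac d2-1} \qquad \text{for every admissible } \ell.
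\end{equation}
\end{theorem}

Given a configuration $\eta$ and a site $z$, let $r(z)$ be the smallest integer $r \ge 1$ such that $z + B_r$ contains both an occupied and an empty site. Let $\pi(z)$ be an occupied site closest to $z$ in the graph distance.

Let $z' \sim z$. Both $\pi(z)$ and $\pi(z')$ lie within distance $Cr(z)$ of $z$. If they are distinct, we join them through $z$ and $z'$ along geodesics and erase loops. This gives a path of length at most $Cr(z)$ whose interior sites are empty. By Lemma~\ref{l.moves}(b), we can therefore fix $C_0(d)$ such that
\[
W(z) := \exp\big(C_0\, r(z)^{5/4}\big)
\]
has the following property. There is a probability measure $\lambda$ on $\Omega$ such that
\begin{equation}\label{e.overlap}
\PP_{(x,\eta)}[(X_1,\eta_1) \in \cdot\,] \ge \frac{r(z)^{d+1}}{W(z)}\,\lambda \qquad \text{for both } x = \pi(z) \text{ and } x = \pi(z').
\end{equation}
We add a subscript $k$ to $r$, $\pi$ and $W$ when $\eta = \eta_k$. Since $\P[r_k(z) > s] \le Ce^{-cs^d}$ and $d \ge 2$, all moments of $W_k(z)$ are finite. Our Dirichlet energy is
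\[
\cE_k := \sum_{z \in B_{2n^2}}\sum_{z' \sim z}W_k(z)^{-1}\big(u_k(\pi_k(z)) - u_k(\pi_k(z'))\big)^2.
\]
We call a time $k \in \{0,\dots,n\}$ \emph{good} if the following $\F_k$-measurable conditions hold.
\begin{itemize}
\item[(G1)] $r_k(z) \le (\log n)^{2/3}$ for all $z \in B_{2n^2}$.
\item[(G2)] $|Q\cap O_k| \ge \rho\ell^d/2$ and $\sum_{z \in Q}W_k(z)^{d/2} \le (1 + \E[W_0(0)^{d/2}])\ell^d$, for all admissible $\ell$ and all $Q \in \cQ_\ell$.
\item[(G3)] $u_k(\Zd\setminus B_{n^2}) \le n^{-d}$.
\end{itemize}
Under (G1), we have $W_k(z) \le \exp(C_0(\log n)^{5/6}) = n^{o(1)}$ on $B_{2n^2}$.

\begin{lemma}\label{l.good}
With overwhelming probability, at most $n/10$ times are not good.
\end{lemma}

\begin{proof}
By \eqref{e.annealed} and (R2), w.o.p.\ (G3) holds at all times. By (R3), applied to $\eta(0)$ and to $W(0)^{d/2}\1_{\{r(0) \le (\log n)^{2/3}\}}$, w.o.p.\ (G2) holds at all times at which (G1) does.

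Let $s := \lceil\sqrt n\rceil$, and let $E_k \in \F_k$ be the event that $q_s * \eta_k \in [\frac\rho2,\frac{1+\rho}2]$ on $B_{3n^2}$. By \eqref{e.density}, w.o.p.\ $E_k$ occurs for every $k \le n$. Let $J_k$ be the indicator of the event that $E_k$ occurs and (G1) fails at time $k+s$. It is $\F_{k+s}$-measurable. Since $2d/3 > 1$, \eqref{e.liggett} gives
\[
\E[J_k \,|\, \F_k] \le Cn^{2d}\exp\big(-c(\log n)^{2d/3}\big) \le \frac1{100}.
\]
We apply Azuma's inequality along each residue class modulo $s$, and find that w.o.p.\ $\sum_{k \le n}J_k \le n/20$. Adding the first $s$ times completes the count.
\end{proof}

\begin{lemma}[Poincar\'e and Nash inequalities]\label{l.poincare}
If $k$ is good and $\ell$ is admissible, then
\[
V_{k,\ell} \le C\ell^2\cE_k \qquad \text{and} \qquad a_k \le C\ell^2\cE_k + C\ell^{-d}.
\]
\end{lemma}

\begin{proof}
Let $f := u_k\circ\pi_k$, which agrees with $u_k$ on $O_k$, and let $f_Q$ be its average over $Q \in \cQ_\ell$. We apply the discrete Sobolev--Poincar\'e inequality with exponent $2d/(d+2)$, and then H\"older's inequality. With sums over pairs of neighbors in $Q$, this gives
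\begin{align*}
\sum_{z \in Q}(f(z) - f_Q)^2 &\le C\Big(\sum_{z \sim z'}|f(z) - f(z')|^{\frac{2d}{d+2}}\Big)^{\frac{d+2}d}\\
&\le C\Big(\sum_{z \in Q}W_k(z)^{\frac d2}\Big)^{\frac2d}\sum_{z \sim z'}W_k(z)^{-1}(f(z) - f(z'))^2.
\end{align*}
The left side is at least the contribution of $Q$ to $V_{k,\ell}$, so the first inequality follows from (G2). For the second one, we use (G2) and (G3):
\[
a_k \le V_{k,\ell} + \sum_{Q \in \cQ_\ell}\frac{u_k(Q)^2}{|Q\cap O_k|} + n^{-d} \le V_{k,\ell} + C\ell^{-d}. \qedhere
\]
\end{proof}

The next lemma replaces the energy identity \eqref{e.energy}.

\begin{lemma}[Dissipation]\label{l.dissip}
The sequence $(a_k)$ is non-increasing. Moreover, let $(\beta_k)$ be a positive sequence adapted to $(\F_k)$, and let $I \subseteq \{0,\dots,n-1\}$ be deterministic. With overwhelming probability,
\[
\sum_{k \in I}\frac{a_k - a_{k+1}}{\beta_k} \ge c\,\#\{k \in I : k \text{ is good and } \cE_k \ge \beta_k\} - n^{\frac34}.
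\]
\end{lemma}

\begin{proof}
By \eqref{e.ck}, we have $u_{k+1}(y) = \EG[u_k(X^{k+1,y}_k)]$ for $y \in O_{k+1}$. We sum the corresponding conditional variances over $y$. Since $y \mapsto X^{k+1,y}_k$ is a bijection onto $O_k$, we obtain
\begin{equation}\label{e.delta}
\Delta_k := a_k - a_{k+1} = \sum_{x \in O_k}\EG\Big[\big(u_k(x) - u_{k+1}(X^{k,x}_{k+1})\big)^2\Big] \ge 0.
\end{equation}
Let $Y_k := \min(\Delta_k/\beta_k, n^{1/10})$. By Azuma's inequality, it suffices to show that $\E[Y_k \,|\, \F_k] \ge c$ whenever $k$ is good and $\cE_k \ge \beta_k$.

We condition on $\F_k$. Then $u_{k+1}$ and the event $G := \{\Delta_k \le n^{1/10}\beta_k\}$ are determined by $\eta_{k+1}$. If $\P[G^c \,|\, \F_k] \ge n^{-1/10}$, then $\E[Y_k \,|\, \F_k] \ge 1$. So we assume the contrary, and set
\[
b(x) := \E\Big[\1_G\big(u_k(x) - u_{k+1}(X^{k,x}_{k+1})\big)^2 \,\Big|\, \F_k\Big] \qquad (x \in O_k).
\]
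By \eqref{e.delta}, we have $\sum_x b(x) = \E[\1_G\Delta_k \,|\, \F_k] \le \beta_k\E[Y_k \,|\, \F_k]$.

Let $z \in B_{2n^2}$ and $z' \sim z$. Write $x = \pi_k(z)$, $x' = \pi_k(z')$ and $\alpha = r_k(z)^{d+1}/W_k(z)$, and let $\lambda$ be as in \eqref{e.overlap}. By (G1), we have $\alpha \ge 2n^{-1/10}$. Since $\alpha\lambda(G^c) \le \P[G^c \,|\, \F_k]$, it follows that $\lambda(G) \ge 1/2$. Viewing $u_{k+1}(y)$ as a function $U$ of $(y,\eta_{k+1}) \in \Omega$, we get
\[
b(x) + b(x') \ge \alpha\int_G\big[(u_k(x) - U)^2 + (u_k(x') - U)^2\big]\,\d\lambda \ge \frac\alpha4\big(u_k(x) - u_k(x')\big)^2.
\]
Both $x$ and $x'$ are within distance $Cr_k(z)$ of $z$. Hence
\begin{align*}
\cE_k &\le 4\sum_{z \in B_{2n^2}}\sum_{z' \sim z}r_k(z)^{-d-1}\big(b(\pi_k(z)) + b(\pi_k(z'))\big)\\
&\le C\sum_{x \in O_k}b(x)\sum_{z \in \Zd}(1 + |z - x|)^{-d-1} \le C\beta_k\E[Y_k \,|\, \F_k],
\end{align*}
which is the required bound.
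\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.nash}]
Let $\Psi(a) := a^{-2/d} + n^{1/5}\log(1/a)$, a convex decreasing function. Suppose that $k$ is good and that $a_k \ge C_1n^{-d/2}$. With $C$ as in Lemma~\ref{l.poincare}, the integer $\ell = \lceil\max((2C/a_k)^{1/d},n^{1/10})\rceil$ is admissible if $C_1$ is large enough, and that lemma gives
\[
\cE_k \ge \frac{a_k}{2C\ell^2} \ge \frac{c_1}{|\Psi'(a_k)|}.
\]
We apply Lemma~\ref{l.dissip} with $\beta_k = c_1/|\Psi'(a_k)|$ and $I = \{0,\dots,n-1\}$, together with Lemma~\ref{l.good}. W.o.p., either $a_n < C_1n^{-d/2}$, or
\[
\Psi(a_n) \ge \sum_{k < n}|\Psi'(a_k)|(a_k - a_{k+1}) \ge cn.
\]
If the first alternative fails, then $n^{1/5}\log(1/a_n) = o(n)$. In both cases we conclude that
\begin{equation}\label{e.l2}
a_n \le Cn^{-\frac d2} \qquad \text{w.o.p.}
\end{equation}
For $y \in B_{n^2}$, the bound \eqref{e.sup} follows from \eqref{e.ck} with $k = \lfloor n/2\rfloor$, the Cauchy--Schwarz inequality, \eqref{e.l2} and (R1). For the other values of $y$, it follows from \eqref{e.annealed} and (R2).

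We now apply Lemma~\ref{l.dissip} with $\beta_k = C_2n^{-d/2-1}$ and $I = \Z\cap[n/3,2n/3]$. By \eqref{e.l2}, the sum on the left side is w.o.p.\ at most $Cn/C_2$, while $I$ contains at least $n/5$ good times. If $C_2$ is large enough, then one of these times satisfies $\cE_k < \beta_k$, and Lemma~\ref{l.poincare} gives \eqref{e.flat}.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

It remains to prove Theorem~\ref{t.cond} and the lower bound \eqref{e.farlower}.

\subsection{Localization and the upper bound}

\begin{proof}[Proof of Theorem~\ref{t.cond}(i)]
Let $n_j := \lfloor 16^{-j}n\rfloor$ and $R_j := 2^{-j-1}K\sqrt n$, and let $J$ be the first index with $n_J \le \sqrt n$. Define
\[
E_J := \{X^*_{n_J} \ge R_J\}, \qquad E_j := \Big\{\sup_{n_{j+1} \le t \le n_j}|X_t - X_{n_{j+1}}| \ge R_j\Big\} \quad (0 \le j < J).
\]
If $X^*_n \ge K\sqrt n$, then one of these events occurs. Since $R_J \ge n^{3/8}/4$, \eqref{e.annealed} and (R2) show that w.o.p.\ $\PG[E_J] \le n^{-1}$.

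Let $j < J$. If no $E_i$ with $i > j$ occurs, then $|X_{n_{j+1}}| \le R_j$. We use the Markov property and \eqref{e.sup} at time $n_{j+1}$, and then Lemma~\ref{l.count} on the time interval $[n_{j+1},n_{j+1}+n_j]$, together with (R2). W.o.p., for all $j < J$,
\begin{align*}
\PG\Big[E_j\setminus\bigcup_{i > j}E_i\Big] &\le Cn_{j+1}^{-\frac d2}\sum_{\substack{x \in O_{n_{j+1}}\\ |x| \le R_j}}\PG\Big[\sup_{0 \le t \le n_j}\big|X^{n_{j+1},x}_{n_{j+1}+t} - x\big| \ge R_j\Big]\\
&\le C\exp(-2^jK/C) + Cn_j^{-\frac12}.
\end{align*}
The sum over $j$ is at most $Ce^{-K/C} + Cn^{-1/4}$, and $K$ is fixed.
\end{proof}

We upgrade this estimate by chaining exit times, in the manner of \cite{barbas}.

\begin{lemma}\label{l.gausstail}
With overwhelming probability, $\EG|X_n| \le C\sqrt n$, and
\[
\PG[|X_n| \ge R] \le Ce^{-R^2/(Cn)} \qquad \text{for all } R \in [0,n^{3/5}].
\]
\end{lemma}

\begin{proof}
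Fix $K_0 \ge 1$ such that the bound in Theorem~\ref{t.cond}(i) is at most $1/8$. By (R1), we may assume that this bound holds for all integer starting points in $[-n,n]^{d+1}$ and all time scales in $[n^{4/5},n]$. Let $A := 8K_0$. We may also assume that $R \ge 2A\sqrt n$, and we set
\[
m := \lceil(An/R)^2\rceil \in [n^{4/5},n], \qquad r := K_0\sqrt m, \qquad k := \lfloor R/(2r)\rfloor.
\]
Let $\tau_0 := 0$, and let $\tau_{j+1}$ be the first integer time after $\tau_j$ at which $X$ is at distance at least $r$ from $X_{\tau_j}$. On the event $\{\tau_j \le n,\ |X_{\tau_j}| \le n\}$, the expectation of $e^{-(\tau_{j+1}-\tau_j)/m}$ under $\PG$, given the past, is at most $\frac18 + e^{-1} \le \frac12$.

Let $E$ be the event that $|X_{s+1} - X_s| \le n^{2/5}$ for all integers $s \in [0,n)$. By Markov's inequality, w.o.p.\ $\PG[E^c] \le \exp(-n^{1/3}) \le e^{-R^2/n}$. Note that $n^{2/5} \le r$. On $E\cap\{|X_n| \ge R\}$, we thus have $\tau_k \le n$, and $|X_{\tau_j}| \le R$ for all $j \le k$. Therefore
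\[
\PG\big[E\cap\{|X_n| \ge R\}\big] \le e^{n/m}2^{-k} \le 2\exp\Big(\frac{R^2}{A^2n} - \frac{R^2\log2}{4K_0An}\Big) \le 2e^{-cR^2/n}.
\]
The moment bound follows, since w.o.p.\ $\EG[|X_n|\1_{\{|X_n| \ge n^{3/5}\}}] \le 1$ by \eqref{e.annealed} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cond}(ii)]
Let $y \in O_n$. We use \eqref{e.ck} with $k = \lfloor n/2\rfloor$. Every $z$ is at distance at least $|y|/2$ from $0$ or from $y$. By \eqref{e.sup} and (R1), w.o.p.
\[
p_{0,n}(0,y) \le Cn^{-\frac d2}\Big(\PG\big[|X_k| \ge \tfrac{|y|}2\big] + \PG\big[|X^{n,y}_k - y| \ge \tfrac{|y|}2\big]\Big).
\]
We apply Lemma~\ref{l.gausstail} in both directions of time.
\end{proof}

\subsection{Limit theorems}

\begin{proof}[Proof of Theorem~\ref{t.cond}(iii)]
Fix $\theta \in \R^d$ and $\delta \in (0,1/2)$. Let $m := \lfloor\delta n\rfloor$ and $n' := n - m$. By Lemma~\ref{l.gausstail}, w.o.p.
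\[
\EG\Big|\frac{X_n}{\sqrt n} - \frac{X_n - X_m}{\sqrt{n'}}\Big| + \PG\big[|X_m| > \sqrt{n'}\big] \le C\sqrt\delta.
\]
By the Markov property, up to an error of at most $C(1+|\theta|)\sqrt\delta$, the quantity $\EG[e^{i\theta\cdot X_n/\sqrt n}] - e^{-D|\theta|^2/2}$ is then equal to
\begin{equation}\label{e.weighted}
\EG\Big[\sum_{x \in O_m,\ |x| \le \sqrt{n'}}p_{0,m}(0,x)\Big(e^{i\theta\cdot(X^{m,x}_n - x)/\sqrt{n'}} - e^{-D|\theta|^2/2}\Big)\Big].
\end{equation}
With $C$ as in \eqref{e.sup}, let $w(x) := \min(1,C^{-1}m^{d/2}p_{0,m}(0,x))$ for $|x| \le \sqrt{n'}$. These weights depend only on the process up to time $m$, and w.o.p.\ the minimum with $1$ has no effect. We apply Proposition~\ref{p.many} from time $m$, on the time scale $n'$ and with $\eps = \delta^{(d+1)/2}$. By (R2), the modulus of \eqref{e.weighted} is w.o.p.\ at most $C\sqrt\delta$. Since $\delta$ is arbitrary, we have shown that for all $\theta \in \R^d$ and $\eps' > 0$,
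\begin{equation}\label{e.char}
\big|\EG[e^{i\theta\cdot X_n/\sqrt n}] - e^{-D|\theta|^2/2}\big| \le \eps' \qquad \text{w.o.p.}
\end{equation}
The probability measures with first moment at most $C$ form a weakly compact set, and weak convergence to a non-degenerate Gaussian is uniform over rectangles. Hence, for a given $\eps$, statement (iii) follows from the bound $\EG|X_n| \le C\sqrt n$ and finitely many instances of \eqref{e.char}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cond}(iv)]
Both terms vanish if $y \notin O_n$. By \eqref{e.annealed} and (R2), w.o.p.\ both are negligible for all $|y| > n$. So let $y \in O_n$ with $|y| \le n$. By (R1), the estimates below hold w.o.p., simultaneously for all such $y$ and all possible values of $k$.

Let $\delta \in (0,1)$ and $\ell := \lfloor\delta\sqrt n\rfloor$. Let $k$ be as in \eqref{e.flat}, and let $v := p_{n,k}(y,\cdot)$. By \eqref{e.sup}, we have $\sum_x v(x)^2 \le \sup v \le Cn^{-d/2}$. The mass of $u_k$ outside $B_{n^2}$ is at most $n^{-d}$. By \eqref{e.ck}, \eqref{e.flat} and the Cauchy--Schwarz inequality,
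\[
p_{0,n}(0,y) = \sum_{Q \in \cQ_\ell}\frac{u_k(Q)v(Q)}{|Q\cap O_k|} + O\big(\delta n^{-\frac d2}\big) = \frac1{\rho\ell^d}\sum_Q u_k(Q)v(Q) + O\big(\delta n^{-\frac d2}\big).
\]
The second equality uses (R3), and the last sum runs over the whole tiling. We identify its cubes with those of the corresponding tiling of $\R^d$.

By (iii), uniformly in $Q$, the numbers $u_k(Q)$ and $v(Q)$ are within $\delta^{d+1}$ of $\int_Q\bar p_k$ and $\int_Q\bar p_{n-k}(\cdot - y)$ respectively. Each of these four families sums to one over $Q$. Making the two replacements in turn therefore costs at most $C\delta^{d+1}\ell^{-d} \le C\delta n^{-d/2}$. Finally, $\bar p_k$ oscillates by at most $C\delta n^{-d/2}$ on each cube, so
\[
\ell^{-d}\sum_Q\int_Q\bar p_k\int_Q\bar p_{n-k}(\cdot - y) = \bar p_n(y) + O\big(\delta n^{-\frac d2}\big).
\]
The implicit constants do not depend on $\delta$, and we choose $\delta = c\eps$.
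\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{t.cond}(v)]
Let $y \in O_n$ with $|y| \le n^{9/10}$. Set
\[
k := \max(1,\lceil|y|^2/n\rceil), \qquad m := n/k \ge n^{1/5}/2, \qquad t_j := \lfloor jm\rfloor.
\]
Let $S_0 := \{0\}$ and $S_k := \{y\}$. For $0 < j < k$, let $S_j$ be the set of sites of $O_{t_j}$ within distance $\sqrt m$ of $jy/k$. Since $|y|/k \le \sqrt m$, a point of $S_j$ and a point of $S_{j+1}$ are at distance at most $3\sqrt m$.

By (R1), (R3) and (iv), the following holds w.o.p.\ for all such $y$. We have $|S_j| \ge cm^{d/2}$ for $0 < j < k$, and $p_{t_j,t_{j+1}} \ge cm^{-d/2}$ on $S_j\times S_{j+1}$ for $0 \le j < k$. Hence $p_{0,n}(0,y) \ge c^{2k-1}m^{-d/2} \ge c^{2k-1}n^{-d/2}$.
\end{proof}

At larger distances, we tilt the dynamics by a divergence-free form. This gives the tagged particle a velocity while keeping its surroundings in equilibrium.

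\begin{proof}[Proof of \eqref{e.farlower}]
Suppose first that $|y| \ge n^2$. W.o.p.\ there is an empty site within distance $n$ of the origin. By Lemma~\ref{l.moves}(a), the probability of being at $y$ at time $1$ and staying there until time $n$ is then at least $\exp(-C|y|\log|y| - 2dn) \ge e^{-C\Phi(n,y)}$.

Now let $n^{9/10} \le |y| \le n^2$. There are polynomially many such $y$, and the estimates below are uniform over them. Let
\[
t := n - 1, \qquad v := \frac{y}{(1-\rho)t}, \qquad \sigma := \sum_j v_j\sigma^j, \qquad R := |y|\,n^{-\frac18},
\]
with $\sigma^j$ as in \eqref{e.sigma}. Let $\QQ_{(0,\eta)}$ be the law under which, up to time $t$, the clock $e$ rings at rate $1 + \sigma_e^+(\zeta)$ when the state is $\zeta$. At most $C$ rates are modified at any time, each by at most $C|v|$. By Girsanov's formula and the inequality $(1+s)\log(1+s) - s \le s\log(1+s)$, the entropy $H$ of $\QQ_{(0,\eta)}$ relative to $\PP_{(0,\eta)}$ satisfies
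\begin{equation}\label{e.entropy}
H \le Cn|v|\log(1 + C|v|) \le C\Phi(n,y).
\end{equation}

The new generator is $\cL + \mathcal A$, where $\mathcal A := \sum_e\sigma_e^+\nabla_e$. We let it act on translation-invariant functions in $L^2(\la\,\cdot\,|\,0\ra)$. There $\cL$ is self-adjoint with Dirichlet form $\frac12\|\nabla f\|^2$, and $\mathcal A$ is bounded. By antisymmetry, $\la\mathcal Af \,|\, 0\ra = -\la f\dv\sigma \,|\, 0\ra = 0$. Hence the configuration seen from the particle is stationary under $\mathbb Q := \la\QQ_{(0,\eta)} \,|\, 0\ra$. Since $2f\mathcal Af \le \mathcal A(f^2)$, we also have $\la f\mathcal Af \,|\, 0\ra \le 0$.

Under $\mathbb Q$, the particle attempts a jump by the unit vector $z$ at rate $1 + (v\cdot z)^+$. Therefore
\begin{equation}\label{e.drift}
X_t - y = M_t - \sum_{|z| = 1}z\big(1 + (v\cdot z)^+\big)\int_0^t\big(\eta_s(X_s + z) - \rho\big)\,\d s,
\end{equation}
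where $M$ is a martingale with unit jumps and predictable quadratic variation at most $C(1+|v|)n$. With $r := \lfloor\sqrt n\rfloor$, we write $\eta(x+z) - \rho = h_1 + h_2$, where
\[
h_1 := \sum_{k=1}^{r-1}\Big(1 - \frac kr\Big)\big(\eta(x+kz) - \eta(x+(k+1)z)\big), \qquad h_2 := \frac1r\sum_{k=1}^r\big(\eta(x+kz) - \rho\big).
\]
The terms of $h_1$ define a local form $\varphi$ with $\dv\varphi = h_1$ and $\sum_e\varphi_e^2 \le r$. If $\la f^2 \,|\, 0\ra = 1$, then \eqref{e.ibp} and the Cauchy--Schwarz inequality give $|\la h_1f^2 \,|\, 0\ra| \le \sqrt r\,\|\nabla f\|$. For $\lambda \in \R$, it follows that $\la f(\cL + \mathcal A + \lambda h_1)f \,|\, 0\ra \le \lambda^2r/2$. The Feynman--Kac formula then gives the first of the bounds
\[
\E_{\mathbb Q}\Big[e^{\lambda\int_0^th_1(X_s,\eta_s)\,\d s}\Big] \le e^{\lambda^2rt/2}, \qquad \E_{\mathbb Q}\Big[e^{\lambda\int_0^th_2(X_s,\eta_s)\,\d s}\Big] \le \la e^{\lambda th_2} \,|\, 0\ra \le e^{\lambda^2t^2/(8r)}.
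\]
The second one follows from Jensen's inequality, stationarity and Hoeffding's lemma. Both $rt$ and $t^2/r$ are at most $2n^{3/2}$. By \eqref{e.drift} and \eqref{e.freedman}, with overwhelming $\mathbb Q$-probability,
\[
|X_t - y| \le C(1+|v|)n^{0.76} \le C|y|n^{-0.14} \le R.
\]
By stationarity, with overwhelming $\mathbb Q$-probability there is also an empty site within distance $R$ of $X_t$ at time $t$. Let $E$ be the intersection of these two events.

By Markov's inequality, w.o.p.\ $\QQ_{(0,\eta_0)}[E] \ge 1/2$. The entropy inequality then gives $\PP_{(0,\eta_0)}[E] \ge \exp(-2H - 2\log2)$. We apply Lemma~\ref{l.moves}(a) during the last unit of time, and use \eqref{e.entropy} to get
\[
\PP_{(0,\eta_0)}[X_n = y] \ge \exp\big(-C\Phi(n,y) - CR\log(2R)\big).
\]
This completes the proof, since $R\log(2R) \le C|y|n^{-1/10} \le C\Phi(n,y)$.
\end{proof}

\appendix

\section{Technical lemmas}

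The first lemma is a variant of the path construction in \cite[Section~3]{ggm}.

\begin{lemma}\label{l.moves}
There exists $C(d) < \infty$ such that the following holds. Let $L \ge 1$ and $\alpha := \exp(-CL\log(2L))$, and let $(x,\eta) \in \Omega$ have an empty site within distance $L$ of $x$.
\begin{itemize}
\item[(a)] If $|y - x| \le L$, then $\PP_{(x,\eta)}[X_1 = y] \ge \alpha$.
\item[(b)] Let $x'$ be an occupied site, joined to $x$ by a self-avoiding path of length at most $L$ whose interior sites are empty. Then there is a probability measure $\lambda$ on $\Omega$ such that the laws of $(X_1,\eta_1)$ under $\PP_{(x,\eta)}$ and under $\PP_{(x',\eta)}$ are both at least $\alpha\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $d \ge 2$, two sites $z,z'$ that do not carry the tag are joined by a self-avoiding path of length at most $C|z - z'|$ that avoids the tag. If its edges are $e_1,\dots,e_j$, then the sequence of rings $e_1,\dots,e_{j-1},e_j,e_{j-1},\dots,e_1$ exchanges $\eta(z)$ and $\eta(z')$ and changes nothing else.

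In case (a), we use this to bring a hole to the next site of a geodesic from $x$ to $y$, and we move the tagged particle there. The site just vacated is empty, so each further step takes at most $C$ rings. We reach $y$ after at most $CL$ rings.

In case (b), suppose first that $x \sim x'$, and let $z$ be an empty site within distance $L$. We exchange $\eta(z)$ and $\eta(x')$, move the tagged particle to $x'$, and exchange $\eta(z)$ and $\eta(x)$. The result is $(x',\eta)$. In general, we first walk the tagged particle along the path until it is next to $x'$, then do the above, and then ring the edges of the walk in reverse order. Again at most $CL$ rings lead from $(x,\eta)$ to $(x',\eta)$.

In either case, let $m$ be the number of rings, let $\Lambda$ consist of $x$ and the endpoints of the edges used, and let $b \le CL$ be the number of edges that meet $\Lambda$. With probability $e^{-b}/m! \ge \alpha$, the rings of these $b$ edges during $(0,1]$ form exactly the prescribed sequence. This proves (a). With probability $e^{-b} \ge \alpha$, none of these edges rings. On both events, the configuration outside $\Lambda$ evolves by the remaining clocks alone. So in case (b), the law of $(X_1,\eta_1)$ under $\PP_{(x,\eta)}$ given the first event is the same as its law under $\PP_{(x',\eta)}$ given the second. We take $\lambda$ to be this law.
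\end{proof}

Statements of the following type are standard in the theory of non-gradient systems, see \cite{qua,lov} for the tagged particle and \cite[Appendix~3]{kl} for Varadhan's method. We prove the version that we need by this method, treating boundary terms in the spirit of \cite[Lemma~A.3]{ggm}. We use the spectral gap inequality of \cite[Theorem~3.1]{ggm}: for each $\rho' < 1$ there is $C(d,\rho') < \infty$ such that, under the uniform measure on the states of $\Omega_L$ with a given number $N \le \rho'|B_L|$ of particles, every function $F$ satisfies
\begin{equation}\label{e.gap}
\mathrm{Var}(F) \le CL^2\sum_{e \in \B_L}\E\big[(\nabla_eF)^2\big].
\end{equation}

\begin{lemma}\label{l.helmholtz}
The space $\Hg + \Hs$ is dense in $\cH$.
\end{lemma}

\begin{proof}
Let $\phi \in \cH$ be orthogonal to $\Hs$. We show that $\phi$ belongs to the closure of $\Hg$. For $x \in B_k$, let $\cA_k$ denote conditional expectation under $\la\,\cdot\,|\,x\ra$ given the configuration in $B_k$, and let $\cA_{k,z}$ be the same with $B_k\cup\{z\}$ in place of $B_k$.

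Suppose that $s = (s_e)$ satisfies $s_e(\zeta^e) = -s_e(\zeta)$, depends on finitely many sites, and that $s_e(x,\cdot) = 0$ for all but finitely many pairs $(e,x)$. The sum $\bar s$ of all translates of $s$ is then a local form, and
\begin{equation}\label{e.period}
(\bar s,\phi) = \sum_e\int s_e\phi_e\,\d\mu, \qquad \|\bar s\|^2 \le \#\{x : s(x,\cdot) \ne 0\}\sum_e\int s_e^2\,\d\mu.
\end{equation}

\emph{Step 1: a potential in finite volume.}
Let $\ell \ge 2$ and $L := 3\ell$. View $\Omega_L$ as a finite graph whose edges are the moves along $\B_L$. If $s$ is the unit flow around a cycle of this graph, then $\bar s \in \Hs$. All states on the cycle have the same $\mu$-measure, so by \eqref{e.period}, $\cA_L\phi$ sums to zero around it. Hence there is $F : \Omega_L \to \R$ with $\nabla_eF = \cA_L\phi_e$ for all $e \in \B_L$.

Let $\chi$ be the indicator of the event that $B_L$ contains at most $\frac{1+\rho}2|B_L|$ particles. We center $F$ on each set of states with a given number of particles, and multiply it by $\chi$. Now $\nabla_eF = \chi\cA_L\phi_e$. By \eqref{e.gap}, with constants that may depend on $\|\phi\|$,
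\begin{equation}\label{e.F}
\ell^{-2}\int_{\{x \in B_L\}}F^2\,\d\mu \le C\sum_{e \in \B_L}\int_{\{x \in B_L\}}(\nabla_eF)^2\,\d\mu \le C\ell^d.
\end{equation}

\emph{Step 2: cutoff.}
Let $\tilde F := \ell^{-1}\sum_{k=2\ell}^{3\ell-1}\cA_kF$, and let $x \in B_{\ell+1}$. We have $\nabla_e\cA_kF = \cA_k\nabla_eF$ if $e \subseteq B_k$, and $\nabla_e\cA_kF = 0$ if $e\cap B_k = \emptyset$. If $e$ joins $B_k$ to a site $z \notin B_k$, then $x \notin e$ and
\[
\nabla_e\cA_kF = \cA_{k,z}\nabla_eF - \nabla_e(\cA_{k,z} - \cA_k)F.
\]
Each edge is of this last type for at most one $k$, and the pair $(k,z)$ determines $e$. The operators $\cA_{k,z} - \cA_k$, for $z \in B_{k+1}\setminus B_k$, are projections with mutually orthogonal ranges, because $\la\,\cdot\,|\,x\ra$ is a product measure. By \eqref{e.F}, we deduce that
\[
\sum_{e \in \B}\int_{\{x \in B_{\ell+1}\}}(\nabla_e\tilde F)^2\,\d\mu \le C\int_{\{x \in B_L\}}\Big(\sum_{e \in \B_L}(\nabla_eF)^2 + \ell^{-2}F^2\Big)\d\mu \le C\ell^d.
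\]
Let $\kappa$ be a probability vector on $\Zd$ supported in $B_\ell$, with $\kappa \le C\ell^{-d}$ and $|\kappa(x) - \kappa(x')| \le C\ell^{-d-1}$ for $x \sim x'$. Let $G(x,\eta) := \kappa(x)\tilde F(x,\eta)$, and let $g_\ell$ be the sum of all translates of $G$, which is a local function. Only the $2d$ edges containing $x$ can change $\kappa(x)$, so
\[
\sum_e\int(\nabla_eG)^2\,\d\mu \le C\ell^{-2d}\ell^d + C\ell^{-2d-2}\ell^{d+2} \le C\ell^{-d}.
\]
By \eqref{e.period}, the sequence $(\nabla g_\ell)$ is bounded in $\cH$. Let $\phi'$ be one of its weak limit points. It lies in the closure of $\Hg$.

\emph{Step 3: identification of the limit.}
Fix an edge $e$ that does not contain $0$. For $\ell$ large, $\nabla_eg_\ell(0,\cdot)$ is a convex combination of conditional expectations of functions $\chi'\phi_e(0,\cdot)$. Here the conditioning is on the configuration in a box containing $B_\ell$, and the $\chi'$ are translates of $\chi$, which equal $1$ with probability tending to one uniformly. Hence $\nabla_eg_\ell(0,\cdot) \to \phi_e(0,\cdot)$ in $L^2$. It follows that $\phi'' := \phi - \phi'$ vanishes on the edges that do not contain the tag. It is also orthogonal to $\Hs$.

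Let $b = \{0,z\}$ be an edge, let $e$ be an edge disjoint from $b$, and let $\zeta = (0,\eta)$. The moves along $b$ and $e$ commute. We apply the first part of Step 1 to $\phi''$ and to the closed path $\zeta,\zeta^b,\zeta^{be},\zeta^e,\zeta$, and let $L \to \infty$. This gives $\phi''_b(\zeta^e) = \phi''_b(\zeta)$ almost surely. Since $\Zd\setminus b$ is connected, $\phi''_b(0,\cdot)$ is invariant under finite permutations of this set. By the Hewitt--Savage law, it depends only on $\eta(z)$.

By antisymmetry, $\phi''_b(0,\eta) = c_z(1 - \eta(z))$ with $c_{-z} = -c_z$. In other words, $\phi'' = \nabla\xi_\theta$ for some $\theta \in \R^d$. Since $\phi''$ is orthogonal to each $\sigma^j$, \eqref{e.sigma} forces $\theta = 0$. Thus $\phi = \phi'$.
\end{proof}

\end{document}
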